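\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\title[Embedded Willmore surfaces of genus zero]{Embedded Willmore surfaces of genus zero and blow-ups of the Willmore flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:\Sigma\to\R^3$ be a complete noncompact Willmore immersion of genus zero, with $\int_\Sigma|A|^2<+\infty$ and any number of ends. We prove that if $f$ is an embedding, or a limit of embeddings, then its image is a plane or a catenoid. In arbitrary genus, such a surface is minimal exactly when its translation residues vanish. It follows that every blow-up of a Willmore flow of embedded spheres is a catenoid, whatever the energy of the flow.
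\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a connected oriented surface without boundary, and $f:\Sigma\to\R^3$ a smooth immersion with unit normal $n$, area measure $\mu$ and second fundamental form $A$. The mean curvature $H$ is the trace of $A$, so that $\Delta f=Hn$, and $A^0$ denotes the traceless part of $A$. The immersion is called Willmore if it is critical for $W(f)=\frac14\int H^2d\mu$, that is, if
\begin{equation}\label{willmore}
\Delta H+|A^0|^2H=0.
\end{equation}
Equivalently (see \cite{R}), the form $*\eta$ is closed, where
$$\eta=n\,dH-H\,dn-\tfrac12H^2df .$$
The vector $\int_\gamma*\eta$ is the \emph{translation residue} of a closed curve $\gamma$. We write $B_R$ for the ball of radius $R$ about the origin, and $\Sigma_R=f^{-1}(B_R)$.

L\'opez and Ros \cite{L-R} proved that the plane and the catenoid are the only complete embedded minimal surfaces of genus zero with finite total curvature. Our first result says that the fourth order equation \eqref{willmore} adds nothing to this list.

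\begin{thm}\label{main1}
Let $\Sigma$ be noncompact and of genus zero, and let $f:\Sigma\to\R^3$ be a complete Willmore embedding with $\int_\Sigma|A|^2<+\infty$. Then $f(\Sigma)$ is a plane or a catenoid.
\end{thm}

\begin{rem}
The case of one end is due to Li \cite{L}, after the work of Chen and Lamm \cite{C-L} on graphs. Li inverts the surface and applies Bryant's classification of Willmore spheres \cite{Br}. In general the inversion has a singular point for each end, where Bryant's quartic differential may have a double pole. Lamm and Nguyen \cite{L-N} extended the classification to at most three such points, counted with multiplicity. For more points, Michelat and Rivi\`ere \cite{M-R} treat weak limits and bubbles of closed Willmore surfaces, and Martino \cite{Ma} assumes that the equation holds weakly across the singular points. Both conditions exclude ends of logarithmic growth, such as those of the catenoid. Our proof does not use the quartic differential.

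Neither embeddedness nor genus zero can be dropped. Inverting a non-round Willmore sphere at one of its simple points, or the Clifford torus at one of its points, gives a complete non-minimal Willmore surface with $\int|A|^2<+\infty$.
\end{rem}

We call $f$ a \emph{limit of embeddings} if, for every compact domain $K\subset\Sigma$, there are smooth embeddings of $K$ in $\R^3$ which converge to $f|_K$ in $C^1$. Theorem \ref{main1} is a special case of the next result, which allows self-contact, positive genus and a slow growth of the energy.

\begin{thm}\label{main2}
Let $\Sigma$ be noncompact and of finite genus, and let $f:\Sigma\to\R^3$ be a proper Willmore immersion which is a limit of embeddings. Assume that, as $R\to+\infty$,
\begin{equation}\label{growth}
\mu(\Sigma_R)=O(R^2),\qquad \int_{\Sigma_R}H^2d\mu=o(\log R).
\end{equation}
\begin{itemize}
\item[{\rm 1)}] $f$ is minimal if and only if all its translation residues vanish.
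\item[{\rm 2)}] If $\Sigma$ has genus zero, then $f$ is an embedding, and $f(\Sigma)$ is a plane or a catenoid.
\end{itemize}
\end{thm}

For simply connected surfaces we can allow a power growth.

\begin{thm}\label{main3}
Let $f:\R^2\to\R^3$ be a proper Willmore immersion which is a limit of embeddings. If
$$\liminf_{R\to+\infty}R^{-\frac1{12}}\int_{\Sigma_R}\big(H^2+R^{-2}\big)d\mu=0,$$
then $f(\R^2)$ is a plane.
\end{thm}

\begin{rem}
Li and Yin \cite{L-Y} obtained this conclusion for properly embedded Willmore planes on which $|x||A|$ is small near infinity. Theorem \ref{main3} needs no smallness. For instance, it shows that no embedded Willmore plane is smoothly asymptotic to a non-flat cone. We have not tried to optimize the exponent $\frac1{12}$. The helicoid shows that it cannot exceed $1$.
\end{rem}

Our main application concerns the singularities of the Willmore flow $f_t:S^2\to\R^3$, $0\le t<T$. When the curvature concentrates, and in particular when the maximal time $T$ is finite, Kuwert and Sch\"atzle \cite{K-S,K-S1} construct a \emph{blow-up}. This is a proper Willmore immersion $\tilde f:\tilde\Sigma\to\R^3$ with $\tilde A\not\equiv0$, where $\tilde\Sigma$ may be disconnected. It comes with $t_k\to T$, $r_k\to0$ and $x_k\in\R^3$ such that each compact domain $K\subset\tilde\Sigma$ has embeddings $\iota_k:K\to S^2$ with
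\begin{equation}\label{blowup}
r_k^{-1}(f_{t_k}\circ\iota_k-x_k)\to\tilde f\quad\text{smoothly on }K.
\end{equation}
By a theorem of Chill, Fa\v sangov\'a and Sch\"atzle \cite{C-F-S}, no component of $\tilde\Sigma$ is compact.

\begin{thm}\label{main4}
Let $\tilde f$ be a blow-up of a Willmore flow of spheres, and assume that the maps $f_{t_k}$ are embeddings. Then $\tilde f(\tilde\Sigma)$ is a single catenoid. Moreover, $\tilde\Sigma$ has finitely many components, and $\tilde f$ maps each of them diffeomorphically onto this catenoid.
\end{thm}

\begin{rem}
Kuwert and Sch\"atzle \cite{K-S2} showed that no singularity forms if $W(f_0)\le8\pi$, and Lamm and Nguyen \cite{L-N} analysed the blow-ups when $W(f_0)\le16\pi$. Theorem \ref{main4} has no restriction on the energy. Embeddedness has to be assumed at the times $t_k$, since the flow need not preserve it.
\end{rem}

To describe the proofs, identify $\R^3$ with the imaginary part of the quaternions $\HH$, and put
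$$\omega=dH-*\eta .$$
On a Willmore surface this $\HH$-valued form satisfies
\begin{equation}\label{dirac}
d\omega=0,\qquad df\wedge\omega=0.
\end{equation}
In particular $f\omega$ is closed as well. These facts are known: they are a form of Rivi\`ere's conservation laws \cite{R}, and up to conventions $\omega$ is the differential of the one-step B\"acklund transform in \cite{B-F}. If the translation residues vanish, then $\omega=d\lambda$, and $\lambda$ solves the Dirac equation $df\wedge d\lambda=0$ of Kamberov, Pedit and Pinkall \cite{K-P-P}. We want to show that $\lambda$ is constant.

Embeddedness enters through the following identity. It amounts to applying the spinorial Reilly formula, as used by Hijazi, Montiel and Zhang \cite{H-M-Z}, on both sides of a surface to the Cauchy integral of $\lambda$. We give a direct proof.

\begin{lem}\label{identity}
Let $\Omega\subset\R^3$ be a bounded open set with smooth boundary $S$, oriented as $\partial\Omega$, and let $\lambda\in C^\infty(S,\HH)$. There is a function $\Psi\in W^{1,2}(\R^3\setminus S,\HH)$, with trace $\Psi^+$ from $\Omega$ and trace $\Psi^-$ from the other side, such that $\Psi^+-\Psi^-=\lambda$ and the following holds. If $G=d\Psi$ on $\R^3\setminus S$ and $\psi=\Psi^++\Psi^-$, then
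\begin{equation}\label{id1}
\|G\|_{L^2}^2=-\int_S\re\big(\bar\psi\,dx\wedge d\lambda\big),
\end{equation}
and for every smooth real $1$-form $\varphi$ with compact support in $\R^3$,
\begin{equation}\label{id2}
\Big|\int_Sd\lambda\wedge\varphi\Big|\le\|G\|_{L^2}\|d\varphi\|_{L^2}.
\end{equation}
\end{lem}

We cut a noncompact surface along a large sphere, close it up with discs, and make $\lambda$ constant on each disc. Estimating the resulting error in \eqref{id1} gives the next lemma, from which the four theorems are deduced. Put
$$E(R)=\int_{\Sigma_{2R}\setminus\Sigma_R}\big(|A|^2+R^{-2}\big)d\mu .$$

\begin{lem}\label{vanishing}
Let $\Sigma$ be noncompact, and let $f:\Sigma\to\R^3$ be a proper Willmore immersion which is a limit of embeddings. Assume that $\omega$ is exact, that $f\omega$ is exact outside a compact set, and that
$$\liminf_{R\to+\infty}R^{-\frac1{12}}E(R)=0.$$
Then $f$ is minimal.
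\end{lem}

Unless stated otherwise, $C$ denotes a universal constant.

\section{Quaternion-valued functions on a closed embedded surface}

In this section we prove Lemma \ref{identity}, and then estimate the oscillation of $\psi$. Let $e_1,e_2,e_3$ be the imaginary units, so that $dx=\sum e_jdx^j$.

\subsection{The proof of Lemma \ref{identity}}

For an $\HH$-valued $1$-form $\alpha=\sum\alpha_jdx^j$, write $[\alpha]=\sum e_j\alpha_j$. Since $\bar e_j=-e_j$, and $e_je_l=-\sum_k\varepsilon_{jkl}e_k$ for $j\ne l$, we have
\begin{equation}\label{algebra}
\mathcal B(\alpha,\beta):=\int_{\R^3}\re\big(\bar\alpha\wedge dx\wedge\beta\big)=\int_{\R^3}\Big(\langle[\alpha],[\beta]\rangle-\langle\alpha,\beta\rangle\Big).
\end{equation}
Thus $\mathcal B$ is a bounded symmetric form on $L^2$.

Extend $\lambda$ smoothly to $\R^3$, and put $\alpha=\one_\Omega\,d\lambda$. The operator $D=\sum e_j\partial_j$ satisfies $D^2=-\Delta$. Let $w$ be the Newtonian potential with $-\Delta w=[\alpha]$, and let $u=Dw$. As $[\alpha]$ is bounded and compactly supported, $u\in W^{1,2}(\R^3)$, and $[du]=Du=[\alpha]$. Define
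$$\Psi=\one_\Omega\lambda-u .$$
Then $\Psi^+-\Psi^-=\lambda$, $\psi=\lambda-2u$, $G=\alpha-du$ and $[G]=0$.

Approximating $u$ in $W^{1,2}$ by smooth functions with compact support, we get from Stokes' theorem that $\mathcal B(du,du)=0$ and
$$\mathcal B(\alpha,\alpha)=\int_S\re\big(\bar\lambda\,dx\wedge d\lambda\big),\qquad
\mathcal B(du,\alpha)=\int_S\re\big(\bar u\,dx\wedge d\lambda\big).$$
Hence $\mathcal B(G,G)=\int_S\re(\bar\psi\,dx\wedge d\lambda)$. On the other hand, $\mathcal B(G,G)=-\|G\|_{L^2}^2$ by \eqref{algebra}. This proves \eqref{id1}. Finally,
$$\int_{\R^3}G\wedge d\varphi=\int_\Omega d\lambda\wedge d\varphi=\int_S\lambda\,d\varphi=-\int_Sd\lambda\wedge\varphi,$$
which gives \eqref{id2}. \qed

\subsection{The oscillation of $\psi$}

A \emph{patch} is an open subset of $S$ which, in some orthonormal coordinates $(y,z)\in\R^2\times\R$, is a graph $z=w(y)$ with $|\nabla w|\le1$ over a disc of radius at most $1$. Integration along vertical lines gives, for any patch $U$,
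\begin{equation}\label{trace}
\|v\|_{L^2(U)}\le C\|v\|_{W^{1,2}(\R^3)} .
\end{equation}
The point of the next estimate is that it does not depend on the distance between different sheets of $S$.

\begin{lem}\label{oscillation}
In the situation of Lemma \ref{identity}, let $0<\delta\le\frac1{20}$, and let $V$ be either the shell $\{1-\delta<|x|<1+\delta\}$ or the ball $B_{1+\delta}$. Assume that $S\cap V$ is covered by patches $U_1,\dots,U_N$, and that
$$\lambda=c+\sum_{a=1}^Nh_a\quad\text{on }S\cap V,$$
where $c$ is locally constant, $h_a\in C_c^1(U_a,\HH)$ and $|h_a|+|\nabla h_a|\le M$. Then there is a locally constant function $b$ on $S\cap V$ such that
$$\|\psi-b\|_{L^2(S\cap V)}\le C\delta^{-1}N^{\frac12}\big(\|G\|_{L^2}+NM\big).$$
\end{lem}

\begin{proof}
We remove the jump of $\Psi$ in two steps. Since $V$ is simply connected, each component $Z$ of $S\cap V$ divides $V$ into two parts. Let $V_Z$ be the part which does not contain a fixed point of $V\setminus S$. The sum $P=\sum_Z\pm c|_Z\one_{V_Z}$ is locally finite, because a compact subset of $V$ meets only finitely many $Z$. It is locally constant on $V\setminus S$, and for the right choice of signs $P^+-P^-=c$. Both traces $P^\pm$ are locally constant on $S\cap V$.

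Next, write $U_a$ as a graph $z=w(y)$, and define
$$Q_a(y,z)=\pm h_a(y,w(y))\big(1-z+w(y)\big)\quad\text{if }0<z-w(y)<1,$$
and $Q_a=0$ elsewhere. This function is locally Lipschitz off $U_a$, and for the right sign its jump across $U_a$ is $h_a$. So $Q=\sum Q_a$ has jump $\sum h_a$ across $S$, and $|Q|+|dQ|\le CNM$ off $S$.

The function $v=\Psi-P-Q$ has no jump in $V$. Therefore $v\in W^{1,2}(V)$ and
$$\|dv\|_{L^2(V)}\le\|G\|_{L^2}+CNM .$$
Let $v_0$ be the mean of $v$. The Poincar\'e constant of $V$ is bounded independently of $\delta$, as the shell is uniformly bi-Lipschitz to $S^2\times(-\delta,\delta)$. By reflection across $\partial V$ and a cutoff at scale $\delta$, the function $v-v_0$ extends to $\R^3$ with $W^{1,2}$-norm at most $C\delta^{-1}\|dv\|_{L^2(V)}$. Take $b=2v_0+P^++P^-$. Then
$$\psi-b=2(v-v_0)+Q^++Q^-,$$
and the lemma follows by applying \eqref{trace} on each patch.
\end{proof}

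\section{Willmore surfaces with vanishing residues}

In this section we verify \eqref{dirac}, choose the shells in which the surface will be cut, and prove Lemma \ref{vanishing}.

\subsection{The proof of \eqref{dirac}}

From $\Delta f=Hn$ and $\Delta n=-\nabla H-|A|^2n$ we obtain
$$\operatorname{div}\eta=n\Delta H-H\Delta n-H\nabla H-\tfrac12H^3n=\big(\Delta H+|A^0|^2H\big)n .$$
Hence $d\omega=0$.

At a given point, let $\tau_1,\tau_2\in\R^3$ be a positive orthonormal frame of principal directions, with dual frame $\theta^1,\theta^2$, and write $A^0=\operatorname{diag}(\kappa,-\kappa)$ and $dH=H_1\theta^1+H_2\theta^2$. Then $df=\tau_1\theta^1+\tau_2\theta^2$ and
\begin{equation}\label{stareta}
*\eta=n(H_1\theta^2-H_2\theta^1)+H\kappa(\tau_1\theta^2+\tau_2\theta^1).
\end{equation}
Using $\tau_1^2=\tau_2^2=-1$, $\tau_1n=-\tau_2$ and $\tau_2n=\tau_1$, we find
$$df\wedge*\eta=(\tau_1H_2-\tau_2H_1)\,\theta^1\wedge\theta^2=df\wedge dH .$$
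This is the second equation in \eqref{dirac}. \qed

Note that $\omega$ changes sign when the orientation of $\Sigma$ is reversed, and that the form associated with $f/r$ is $r\omega$.

\subsection{The choice of a shell}

We use the $\epsilon$-regularity theorem of Kuwert and Sch\"atzle \cite[Theorem 2.10]{K-S}. There is an $\epsilon_0\in(0,1)$ such that, for a proper Willmore immersion $f$,
$$\int_{f^{-1}(B_\rho(x))}|A|^2d\mu<\epsilon_0\quad\Longrightarrow\quad|A|\le C\rho^{-1}\ \text{ on }f^{-1}(B_{\rho/2}(x)).$$

\begin{lem}\label{shell}
Let $f$ be a proper Willmore immersion and $R>0$. There are $r\in[R,2R]$ and $\delta\in(0,\frac1{20}]$, with $\delta^{-1}\le C(1+E(R))$, for which the following holds. Put
$$\hat f=\frac fr,\qquad\vartheta=\frac{|\hat f|-1}{\delta},\qquad T_a=\{|\vartheta|<a\}\subset\Sigma,$$
and mark the quantities associated with $\hat f$ by a hat. Then $\hat\mu(T_4)\le1$, and on $T_4$ we have
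$$|\hat A|\le C\delta^{-1},\qquad|\hat\omega|\le C\delta^{-2}\min\big\{1,\|H\|_{L^2(\Sigma_{2R}\setminus\Sigma_R)}\big\}.$$
\end{lem}

\begin{proof}
Divide $[R,2R]$ into $J=\lfloor E(R)/\epsilon_0\rfloor+1$ equal intervals. One of the corresponding shells contributes less than $\epsilon_0$ to $E(R)$. Let $r$ be the midpoint of its interval, and $\delta=\frac1{20J}$. Then $\hat\mu(T_5)\le1$ and $\int_{T_5}|\hat A|^2d\hat\mu<\epsilon_0$. By $\epsilon$-regularity, $|\hat A|\le C\delta^{-1}$ on $T_{9/2}$.

After dilation by $\delta^{-1}$, a neighbourhood of any point of $T_4$ is thus a graph over a disc of universal radius, with universal $C^2$ bounds. On this graph \eqref{willmore} is a linear elliptic equation for $H$ in divergence form, with Lipschitz leading coefficients and bounded potential. Interior estimates give
$$\delta|\hat H|+\delta^2|\nabla\hat H|\le C\|\hat H\|_{L^2(T_5)}\quad\text{on }T_4 .$$
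Since $|\omega|\le C(|\nabla H|+|H||A|)$, the lemma follows.
\end{proof}

From now on, $\chi$ denotes a smooth function of $\vartheta$, with values in $[0,1]$, which equals $1$ for $\vartheta\le-\frac12$ and $0$ for $\vartheta\ge\frac12$, and satisfies $|d\chi|\le C\delta^{-1}$ in the metric of $\hat f$.

\subsection{The proof of Lemma \ref{vanishing}}

Fix a smooth real $1$-form $\varphi$ with compact support in $\R^3$. We claim that, for all large $R$,
\begin{equation}\label{claim}
\Big|\int_\Sigma\omega\wedge f^*\varphi\Big|\le C\big(1+E(R)\big)^6R^{-\frac12}\|d\varphi\|_{L^2}.
\end{equation}
Choose a connected compact set $\Gamma\subset\Sigma$ whose interior contains $f^{-1}(\supp\varphi)$, and outside which $f\omega$ is exact. Take $R$ so large that $\Gamma\subset\Sigma_{R/2}$, and apply Lemma \ref{shell}. Then $\vartheta<-4$ on $\Gamma$. Lengths on $\Sigma$ will be measured in the metric of $\hat f$. Write $\hat\omega=d\lambda$.

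\medskip
\noindent\emph{Step 1: cutting off $\lambda$.} Let $\rho=c_0\delta$, where $c_0\le\frac1{10}$ is a small universal constant. By the curvature bound, $\hat f$ maps each intrinsic ball of radius $2\rho$ centred in $T_3$ onto a graph of slope at most $\frac1{10}$. Choose a maximal $\frac\rho8$-separated set $\{p_a\}$ in $T_3$. The balls $B(p_a,\frac\rho8)$ cover $T_3$, and by the area bound their number is at most $C\delta^{-2}$. On each of them the oscillation of $\lambda$ is at most $C\delta^{-1}$. Two points of one component of $T_3$ are joined by a chain of distinct balls of this covering. Hence there is a locally constant function $c$ on $T_3$ with
\begin{equation}\label{osc}
|\lambda-c|\le C\delta^{-3}.
\end{equation}
Define $\lambda'$ on $\{\vartheta<3\}$ by
$$\lambda'=\lambda\ \text{ on }\{\vartheta\le-\tfrac12\},\qquad\lambda'=c+\chi(\lambda-c)\ \text{ on }T_3 .$$
It is smooth, and locally constant where $\vartheta>\frac12$.

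By \eqref{dirac}, the form $s=d\hat f\wedge d\lambda'$ is supported in $\{|\vartheta|\le\frac12\}$, where it equals $d\hat f(\lambda-c)\wedge d\chi$. On $T_3$ we have
$$d\hat f(\lambda-c)=d\big(\hat f(\lambda-c)\big)-f\omega=d\beta$$
for some function $\beta$. Therefore
\begin{equation}\label{source}
s=d(\beta\,d\chi),\qquad\|s\|_{L^2}\le C\delta^{-4}.
\end{equation}

\medskip
\noindent\emph{Step 2: closing up the surface.} Let $K$ be a compact domain containing $\hat f^{-1}(\bar B_2)$, and let $f_m:K\to\R^3$ be embeddings converging to $\hat f$ in $C^1$. By Sard's theorem there is a $t\in(1+\frac52\delta,1+\frac{11}4\delta)$ such that every $f_m$ is transverse to $\partial B_t$. For large $m$, the set $K_m=f_m^{-1}(\bar B_t)$ is a compact surface with boundary, contained in $\{\vartheta<3\}$, and $\lambda'$ is locally constant near $\partial K_m$.

The set $f_m(\partial K_m)$ consists of finitely many disjoint circles in $\partial B_t$. Fix a point of $\partial B_t$ off these circles. Each circle bounds a spherical disc which misses this point, and any two such discs are nested or disjoint. Push the discs out of $\bar B_t$, each one further than those which it contains, and smooth the result outside $\bar B_t$. We obtain a smooth closed embedded surface $S_m$, consisting of $f_m(K_m)$ and of disjoint discs outside $\bar B_t$. It may be disconnected. It bounds the open set of points from which a generic ray meets it an odd number of times, and we orient it as the boundary of this set.

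We identify $K_m$ with $f_m(K_m)$. The orientations of $S_m$ and $\Sigma$ differ on $K_m$ by a locally constant sign $\sigma$. Extend $\lambda'$ to $S_m$ by a constant on each disc, and let $G_m$ and $\psi_m$ be given by Lemma \ref{identity}. Then \eqref{id1} reads
\begin{equation}\label{split}
\|G_m\|_{L^2}^2=-\int_{K_m}\sigma\re(\bar\psi_ms)-\int_{K_m}\sigma\re(\bar\psi_ms_m),
\end{equation}
where
$$s_m=d(f_m-\hat f)\wedge d\lambda'=d\big((f_m-\hat f)\,d\lambda'\big).$$

\medskip
\noindent\emph{Step 3: the estimate of $G_m$.} We first apply Lemma \ref{oscillation} to $\lambda'$ on the shell $V$. Take a partition of unity $\{\xi_a\}$ on $T_3$, with $\xi_a$ supported in $B(p_a,\frac\rho4)$ and $|d\xi_a|\le C\delta^{-1}$. Let $\zeta$ be a cutoff function of $\vartheta$ which equals $1$ on $T_{3/2}$ and is supported in $T_2$. Put $h_a=\xi_a\zeta\chi(\lambda-c)$, keeping only those $a$ for which $B(p_a,\frac\rho4)$ meets $T_2$. For these $a$ and for large $m$, the ball $B(p_a,2\rho)$ lies in $K_m$ and contains a patch of $S_m$ which contains $B(p_a,\frac\rho4)$. Also $S_m\cap V\subset T_{3/2}$. By \eqref{osc}, the hypotheses of Lemma \ref{oscillation} hold with $N\le C\delta^{-2}$ and $M\le C\delta^{-4}$. So there is a locally constant $b_m$ with
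$$\|\psi_m-b_m\|_{L^2(S_m\cap V)}\le C\delta^{-2}\big(\|G_m\|_{L^2}+\delta^{-6}\big).$$
The form $\beta\,d\chi$ has compact support in $S_m\cap V$. Hence $s$ has integral zero over each component of $S_m\cap V$, and we may replace $\psi_m$ by $\psi_m-b_m$ in the first integral of \eqref{split}. By \eqref{source}, this integral is at most $C\delta^{-6}(\|G_m\|_{L^2}+\delta^{-6})$ in absolute value.

For the second integral we apply Lemma \ref{oscillation} on the ball $B_{1+\delta}$, with $0$ in place of $c$. We use a fixed finite covering of the compact set $\{\vartheta\le2\}$ by small discs, and a fixed partition of unity. Then $N$ and $M$ depend on $f$ and $R$, but not on $m$. The form $(f_m-\hat f)\,d\lambda'$ has compact support in $S_m\cap B_{1+\delta}$, so locally constant functions again do not contribute. Since $s_m\to0$ uniformly, the second integral is $o(1)(\|G_m\|_{L^2}+1)$ as $m\to+\infty$. We conclude that
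\begin{equation}\label{Gbound}
\limsup_{m\to+\infty}\|G_m\|_{L^2}\le C\delta^{-6}.
\end{equation}

Let $\hat\varphi$ be the pull-back of $\varphi$ under $x\mapsto rx$. Then $\hat f^*\hat\varphi=f^*\varphi$ and $\|d\hat\varphi\|_{L^2}=r^{1/2}\|d\varphi\|_{L^2}$. For large $m$, the support of $\hat\varphi$ meets $S_m$ only in $\Gamma$. There $\sigma$ is constant and $d\lambda'=r\omega$. Letting $m\to+\infty$ in \eqref{id2} and using \eqref{Gbound}, we get
$$r\Big|\int_\Sigma\omega\wedge f^*\varphi\Big|\le C\delta^{-6}r^{\frac12}\|d\varphi\|_{L^2}.$$
This proves \eqref{claim}.

\medskip
\noindent\emph{Step 4: conclusion.} By \eqref{claim} and the assumption on $E(R)$,
\begin{equation}\label{current}
\int_\Sigma\omega\wedge f^*\varphi=0\quad\text{for every }\varphi .
\end{equation}
If $f$ is an embedding, this says that $\omega=0$. In general we have to exclude a cancellation between sheets.

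Let $k(p)$ be the number of preimages of $f(p)$. As $f$ is a proper immersion, the preimage of a small ball about $f(p)$ lies in $k(p)$ disjoint discs, on each of which $f$ is an embedding. Thus $k$ is upper semicontinuous. Being a positive integer, it is locally constant on a dense open set. Let $p$ belong to this set. For $q$ near $p$, the point $f(q)$ has a preimage in each of the $k(p)$ discs, so the images of all these discs coincide near $f(p)$. Reversing the orientation of a disc changes the sign of $\omega$, and hence does not change the integral of $\omega\wedge f^*\varphi$ over it. If $\varphi$ is supported near $f(p)$, all the discs therefore make the same contribution to \eqref{current}. So $\omega=0$ near $p$, and by density $\omega\equiv0$.

The real part of $\omega$ is $dH$, so $H$ is constant, and \eqref{stareta} gives $HA^0=0$. If $H\ne0$, then $f(\Sigma)$ lies in a round sphere. This is impossible, because $f$ is proper and $\Sigma$ is noncompact. Hence $H=0$. \qed

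\section{Surfaces of genus zero and blow-ups of the Willmore flow}

In this section we deduce the theorems from Lemma \ref{vanishing}. We first show that a minimal limit of embeddings is embedded. The obstruction to a multiple covering is the one by which Li \cite{L} shows that the ends of a limit of embeddings have multiplicity one.

\begin{lem}\label{minimal}
A proper minimal immersion $f:\Sigma\to\R^3$ which is a limit of embeddings is an embedding.
\end{lem}

\begin{proof}
A transverse self-intersection persists under $C^1$-small perturbations, so $f$ has none. Consider two sheets through one point, written as graphs over their common tangent plane. If they do not coincide near the point, their difference is asymptotic, together with its gradient, to a nonzero homogeneous harmonic polynomial. The sheets then cross transversally at nearby points, a contradiction. Hence $X=f(\Sigma)$ is a properly embedded surface, and $f:\Sigma\to X$ is a finite covering. Let $\nu$ be a unit normal field of $X$.

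Choose a connected compact domain $X_0\subset X$ such that $K_0=f^{-1}(X_0)$ is connected. Let $f'$ be an embedding, $C^1$-close to $f$, of a larger compact domain $K$. The composition of $f'$ with the nearest point projection to $X$ lifts to a map $\iota:K\to\Sigma$ which is $C^1$-close to the inclusion. So $\iota$ is an embedding whose image contains $K_0$, and
$$f'\circ\iota^{-1}=f+w\,\nu\circ f\quad\text{on }K_0$$
for a continuous function $w$. Since $f'$ is injective, $w$ takes distinct values on each fibre of $f$. The points at which $w$ is largest in their fibre form an open and closed subset of $K_0$, which meets each fibre once. As $K_0$ is connected, the covering has one sheet.
\end{proof}

\subsection{The proofs of Theorems \ref{main2} and \ref{main1}}

By \eqref{growth} there are $R_k\to+\infty$ such that
$$\varepsilon_k:=\|H\|_{L^2(\Sigma_{4R_k}\setminus\Sigma_{R_k/2})}\to0 .$$
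Apply Lemma \ref{ilmanen} of the Appendix with a cutoff function which equals $1$ on $B_{2R_k}\setminus B_{R_k}$ and is supported in $B_{4R_k}\setminus B_{R_k/2}$. Together with the area bound, it shows that $E(R_k)$ is bounded. Let $r_k$ and $\delta_k$ be given by Lemma \ref{shell}. Then $\delta_k$ is bounded away from zero.

Let $\gamma$ be a simple closed curve which separates $\Sigma$, and let $\Sigma'$ be one of its sides. For large $k$, the compactly supported function $\chi$ equals $1$ near $\gamma$. By Stokes' theorem, $\int_\gamma\alpha=\pm\int_{\Sigma'}d\chi\wedge\alpha$ for every closed $1$-form $\alpha$. We take $\alpha=\hat\omega=r_k\omega$ and $\alpha=\hat f\hat\omega=f\omega$. Lemma \ref{shell} gives
$$r_k\Big|\int_\gamma\omega\Big|+\Big|\int_\gamma f\omega\Big|\le C\delta_k^{-3}\varepsilon_k\to0 .$$
So the periods of $\omega$ and $f\omega$ vanish on all separating curves. Since the genus is finite, every simple closed curve outside a suitable compact set separates $\Sigma$. Hence $f\omega$ is exact outside this set.

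If the translation residues vanish, then $\omega$ is exact, and $f$ is minimal by Lemma \ref{vanishing}. Conversely, $\eta=0$ on a minimal surface. This proves 1).

If the genus is zero, every simple closed curve separates. Thus $\omega$ is exact and $f$ is minimal. By Lemma \ref{minimal}, $f$ is an embedding. By Lemma \ref{ilmanen} and the area bound, $\int_{\Sigma_R}|A|^2$ is bounded independently of $R$. The theorem of L\'opez and Ros now gives 2), and Theorem \ref{main2} is proved.

Finally, let $f$ be any complete immersion with $\int|A|^2<+\infty$. By the results of Huber \cite{Hu} and M\"uller and \v Sver\'ak \cite[Section 4]{M-S}, $\Sigma$ is conformally a closed surface with finitely many punctures, and each end has a conformal coordinate $z\to\infty$ in which $|df|\asymp|z|^j$ and $|f|\asymp|z|^{j+1}$ for some integer $j\ge0$. Hence $f$ is proper and satisfies \eqref{growth}. Theorem \ref{main1} follows. \qed

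\subsection{The proof of Theorem \ref{main3}}

The closed forms $\omega$ and $f\omega$ are exact on $\R^2$. By Lemma \ref{ilmanen},
$$E(R/4)\le C\int_{\Sigma_R}\big(H^2+R^{-2}\big)d\mu .$$
So $f$ is minimal by Lemma \ref{vanishing}, and it is an embedding by Lemma \ref{minimal}. Meeks and Rosenberg \cite{Me-R} proved that a properly embedded simply connected minimal surface in $\R^3$ is a plane or a helicoid. The helicoid has cubic area growth, which our assumption excludes. \qed

\subsection{The proof of Theorem \ref{main4}}

The energy decreases along the flow. By the Gauss--Bonnet theorem and \eqref{blowup},
$$\int_{\tilde\Sigma}|\tilde A|^2d\tilde\mu\le4W(f_0)-8\pi .$$
Each compact domain of $\tilde\Sigma$ embeds in $S^2$, so each component of $\tilde\Sigma$ is orientable and of genus zero. It is also complete and noncompact, and so it satisfies \eqref{growth}, as we saw above. By \eqref{blowup}, $\tilde f$ is a limit of embeddings. Theorem \ref{main2} shows that $\tilde f$ maps each component diffeomorphically onto a plane or a catenoid. At least one image is a catenoid $X$, because $\tilde A\not\equiv0$.

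Let $X'$ be the image of another component. By the strong halfspace theorem \cite{H-M}, two disjoint properly immersed minimal surfaces are parallel planes. Hence $X'$ meets $X$. Applying \eqref{blowup} to compact domains which meet both components, we see that no intersection is transverse. As in the proof of Lemma \ref{minimal}, $X$ and $X'$ coincide near each common point, and so $X'=X$. There are finitely many components because $\tilde f$ is proper. \qed

\section{Appendix}

The following is a version of Ilmanen's local Gauss--Bonnet estimate \cite{I}. We include its short proof, since we also need it on annular regions.

\begin{lem}\label{ilmanen}
Let $f:\Sigma\to\R^3$ be a proper immersion of a surface of finite genus $g$. Let $\zeta\in C_c^\infty(\R^3,[0,1])$ satisfy $R|D\zeta|+R^2|D^2\zeta|\le\Lambda$. Then
$$\int_\Sigma\zeta(f)^2|A|^2d\mu\le2\int_\Sigma\zeta(f)^2H^2d\mu+16\pi g+C(\Lambda)R^{-2}\mu\big(f^{-1}(\supp\zeta)\big).$$
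\end{lem}

\begin{proof}
Put $w=\zeta(f)^2$. For a regular value $t>0$, the set $M_t=\{w\ge t\}$ is a compact surface. If it has $b$ boundary curves, its Euler characteristic is at least $-2g-b$. The curvature of these curves in $\R^3$ is at most $|k_g|+|A|$, where $k_g$ is the geodesic curvature. So Fenchel's theorem gives $2\pi b\le\int_{\partial M_t}(|k_g|+|A|)$. Writing $K_f$ for the Gauss curvature, we get from the Gauss--Bonnet theorem
$$-\int_{M_t}K_f\,d\mu\le4\pi g+\int_{\partial M_t}\big(2|k_g|+|A|\big).$$
We integrate over $t\in(0,1)$. Since $|k_g|\le|\nabla^2w|/|\nabla w|$, the coarea formula yields
$$-\int_\Sigma wK_f\,d\mu\le4\pi g+\int_\Sigma\big(2|\nabla^2w|+|A||\nabla w|\big)d\mu .$$
The last integrand vanishes outside $f^{-1}(\supp\zeta)$, and it is at most
$$C(\Lambda)\big(R^{-2}+R^{-1}\zeta(f)|A|\big)\le\tfrac14w|A|^2+C(\Lambda)R^{-2}.$$
The lemma now follows from $|A|^2=H^2-2K_f$.
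\end{proof}

\end{document}
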